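\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\ot}{\otimes}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hs}{h_{\mathrm{Sep}}}
\newcommand{\ov}{\overline}

\title[Multiplicativity of positive tensors and Rapid Decay]{Multiplicativity of positive tensors and Rapid Decay for graph products of quantum groups}
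\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the property of Rapid Decay for discrete quantum groups is preserved by graph products over all finite graphs, and in particular by direct products. The main step is a general theorem: the injective norm is multiplicative on the multilinear forms that positive operators define on Hilbert--Schmidt spaces. This theorem also proves the weak multiplicativity conjecture of quantum information theory with the optimal exponent $1/2$, the analogue of Hastings' two-letter additivity conjecture for R\'enyi entropies of order $2,3,\dots,\infty$, and a sharp multilinear form of Haagerup's Cauchy--Schwarz inequality.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Graph products interpolate between free and direct products. Caspers and Fima \cite{CF} defined them for operator algebras and quantum groups and showed that many properties pass from the vertices to the product. For the property of Rapid Decay (RD) their result is conditional. They obtain (RD) when the direct product over each clique has (RD), and they verify this when the vertices are classical groups or have polynomial growth \cite[Lemma 4.6, Theorem 4.9]{CF}. For groups no condition is needed \cite{Jol, CHR}.

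\vspace{0.2cm}

\noindent The difficulty thus lies in direct products. A Haagerup inequality bounds the norm of a trilinear form, and such norms are not multiplicative under tensor products. For a group the form has nonnegative coefficients, so one can treat the factors one after the other. A quantum group need not have such a basis. Our first result removes the condition.

\begin{thm}\label{Thm=RD}
Let $\Gamma$ be a finite simplicial graph with compact quantum groups $\bG_v$, $v\in V\Gamma$, and let $\bG$ be their graph product. Then $\widehat{\bG}$ has (RD) if and only if every $\widehat{\bG}_v$ has (RD).
\end{thm}

\noindent What remains of positivity for a quantum group is that the trilinear form is given by a positive operator. We show that this is enough. For a positive operator $P$ on a tensor product $\cH_1\ot\dots\ot\cH_k$ of finite dimensional Hilbert spaces put
\[
Q(P)=\max\{\,|\Tr(P(X_1\ot\dots\ot X_k))| \;:\; X_i\in\cB(\cH_i),\ \Vert X_i\Vert_2\le 1\,\},
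\]
where $\Vert\cdot\Vert_2$ is the Hilbert--Schmidt norm. If $P'$ acts on $\bigotimes_i\cH_i'$, we regard $P\ot P'$ as an operator on $\bigotimes_i(\cH_i\ot\cH_i')$, which again has $k$ factors. Multilinear forms $W$ are multiplied in the same way, and $\Vert W\Vert$ is the usual (injective) norm. The following is the main theorem of this paper.

\begin{thm}\label{Thm=Main}
Let $k\ge1$.
\begin{enumerate}
\item For all positive operators $P,P'$ as above, $Q(P\ot P')=Q(P)Q(P')$.
\item For all $k$-linear forms $W_1,\dots,W_n$ on finite dimensional Hilbert spaces,
\[
\Vert W_1\ot\dots\ot W_n\Vert^2\le\Big\Vert\bigotimes_{j=1}^n(W_j\ot\ov W_j)\Big\Vert=\prod_{j=1}^n\Vert W_j\ot\ov W_j\Vert .
\]
In particular, $\lim_n\Vert W^{\ot n}\Vert^{1/n}=\Vert W\ot W\Vert^{1/2}$ if $W$ has real coefficients.
\end{enumerate}
\end{thm}

\noindent So pairing each form with its complex conjugate accounts for the entire failure of multiplicativity. This settles a problem from quantum information theory. For $M\ge0$ on $\bigotimes_i\cH_i$ let $\hs(M)$ be the maximum of $\langle M\xi,\xi\rangle$ over unit vectors $\xi=\xi_1\ot\dots\ot\xi_k$. For a quantum channel $\Phi$ let $\nu_p(\Phi)$ be the maximum of $\Vert\Phi(\rho)\Vert_p$ over density matrices $\rho$. Neither quantity is multiplicative \cite{WH, HW}. The \emph{weak multiplicativity} problem \cite{HM, Mon} asks for a universal $\alpha>0$ such that $\hs(M^{\ot n})\le\hs(M)^{\alpha n}$ whenever $0\le M\le1$. This was known for random projections \cite{Mon} and for the projection onto the antisymmetric subspace \cite{CSW}. The general bounds of \cite{LW} depend on the dimension.

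\begin{thm}\label{Thm=Weak}
We have the following.
\begin{enumerate}
\item If $0\le M_j\le1$, then
\[
\hs(M_1\ot\dots\ot M_n)\le\prod_j\hs(M_j\ot\ov M_j)^{1/2}\le\prod_j\hs(M_j)^{1/2}.
\]
So weak multiplicativity holds with $\alpha=1/2$. No larger exponent is possible.
\item If $p\in\{2,3,\dots,\infty\}$ and $\Phi_1,\dots,\Phi_n$ are quantum channels, then
\[
\nu_p\Big(\bigotimes_j\Phi_j\Big)^2\le\nu_p\Big(\bigotimes_j(\Phi_j\ot\ov\Phi_j)\Big)=\prod_j\nu_p(\Phi_j\ot\ov\Phi_j)\le\prod_j\nu_p(\Phi_j).
\]
\end{enumerate}
\end{thm}

\noindent Hastings \cite{Has} conjectured that additivity holds for all channels of the form $\Phi\ot\ov\Phi$. The equality in (2) proves this for the minimum output R\'enyi entropies of the stated orders. His conjecture itself concerns the von Neumann entropy, which our method does not reach. We also compute the regularized relative entropy of entanglement of the antisymmetric state (Corollary \ref{Cor=Anti}) and extend Haagerup's Cauchy--Schwarz inequality to any number of factors (Corollary \ref{Cor=OH}). To our knowledge all these results are new.

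\vspace{0.2cm}

\noindent The idea of the proof of Theorem \ref{Thm=Main} is as follows. Take optimal $X_i$ for $P^{\ot n}$. A Cauchy--Schwarz inequality lets us split off any set $S$ of copies and replace the $X_i$ on $S$ by the square roots of their marginals. If $S$ is a small random set, then these marginals are close to product states once an even smaller set of copies has been measured. On product states only $Q(P)$ is seen. Removing correlations by conditioning is a method of Raghavendra and Tan \cite{RT}, and its quantum version is due to Brand\~ao and Harrow \cite{BH}. We need a variant in which the measured set is much smaller than $S$.

\subsection*{Structure of this paper}
Section \ref{Sect=Prelim} collects facts on tensors and entropy. Section \ref{Sect=Mult} proves Theorem \ref{Thm=Main}. Section \ref{Sect=Weak} proves Theorem \ref{Thm=Weak}. Section \ref{Sect=RD} treats Rapid Decay and is independent of Section \ref{Sect=Weak}.

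\subsection*{General notation and preliminaries}
Inner products are linear in the first variable and logarithms are natural. In Sections \ref{Sect=Prelim}--\ref{Sect=Weak} all Hilbert spaces are finite dimensional and come with orthonormal bases, and a bar denotes complex conjugation of coefficients. The trace $\Tr$ is not normalized, $\Vert\cdot\Vert_p$ is the Schatten norm, and $S_2(\cH)=\cH\ot\ov\cH$ is $\cB(\cH)$ with the Hilbert--Schmidt inner product. States are identified with density matrices. Results of \cite{CF} are numbered as in the arXiv version.

\section{Preliminaries}\label{Sect=Prelim}

\subsection{Tensors}
A \emph{$k$-tensor} is a $k$-linear form $W:\cK_1\times\dots\times\cK_k\to\mathbb C$ on Hilbert spaces. Its norm $\Vert W\Vert$ is the maximum of $|W|$ on $k$-tuples of unit vectors. We write $W_a=W(e_{a_1},\dots,e_{a_k})$ for its coefficients, and we call $w=\sum_aW_a\,e_{a_1}\ot\dots\ot e_{a_k}$ its \emph{coefficient vector}. The product $W\ot W'$ is the $k$-tensor on the spaces $\cK_i\ot\cK_i'$ with coefficients $W_aW'_b$. Clearly
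\begin{equation}\label{Eqn=Super}
\Vert W\ot W'\Vert\ge\Vert W\Vert\,\Vert W'\Vert .
\end{equation}
We write $W\simeq W'$ if the two tensors agree after a unitary identification of each of the $k$ spaces.

\begin{dfn}
For a positive operator $P$ on $\bigotimes_i\cH_i$ let $T_P$ be the $k$-tensor on the spaces $S_2(\cH_i)$ given by $T_P(X_1,\dots,X_k)=\Tr(P\bigotimes_iX_i)$. We call such tensors \emph{positive}.
\end{dfn}

\noindent Thus $Q(P)=\Vert T_P\Vert$, and
\begin{equation}\label{Eqn=Rules}
T_P\ot T_{P'}=T_{P\ot P'},\qquad \ov{T_P}\simeq T_P,\qquad W\ot\ov W\simeq T_{ww^*}.
\end{equation}
The second relation holds because $T_P$ has real coefficients in orthonormal bases of self-adjoint matrices. The third is checked on matrix units.

\begin{rmk}
The determinant on $\mathbb C^3$ is a $3$-tensor $W$ of norm $1$. Evaluating $W\ot\ov W$ on three normalized identity matrices gives $6/3^{3/2}>1$. So \eqref{Eqn=Super} can be strict for tensors that are not positive.
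\end{rmk}

\noindent An element $X\in S_2(\cH)\ot\cK$ can be written as $X=\sum_aX_a\ot e_a$. We call $\sum_aX_aX_a^*$ its \emph{left marginal}. It is the partial trace of the rank one operator defined by the vector $X\in\cH\ot\ov\cH\ot\cK$ over the last two factors.

\begin{lem}\label{Lem=CS}
We have the following.
\begin{enumerate}
\item $\Vert W\ot W'\Vert^2\le\Vert W\ot\ov W\Vert\,\Vert W'\ot\ov{W'}\Vert$ for all $k$-tensors $W,W'$.
\item Let $P\ge0$ act on $\bigotimes_i\cH_i$ and let $W$ be a $k$-tensor on the spaces $\cK_i$. If $X_i\in S_2(\cH_i)\ot\cK_i$ has norm at most $1$ and left marginal $\rho_i$, then
\[
|(T_P\ot W)(X_1,\dots,X_k)|^2\le T_P(\rho_1^{1/2},\dots,\rho_k^{1/2})\;\Vert T_P\ot W\ot\ov W\Vert .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $R=\bigotimes_iR_i$ be a tensor product of rectangular matrices with $\Vert R_i\Vert_2\le1$, and let $y,z$ be matrices for which $y^*Rz$ is defined and square. By polar decomposition $R=|R^*|^{1/2}V|R|^{1/2}$ for a partial isometry $V$. The Cauchy--Schwarz inequality gives
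\begin{equation}\label{Eqn=CS}
|\Tr(y^*Rz)|^2\le\Tr(yy^*|R^*|)\,\Tr(zz^*|R|)\le\Tr\Big(yy^*\bigotimes_i|R_i^*|\Big)\,Q(zz^*).
\end{equation}

\noindent (1) View unit vectors $X_i\in\cK_i\ot\cK_i'$ as matrices $R_i$. Then $(W\ot W')(X_1,\dots,X_k)=y^*Rz$ with $y=\ov w$ and $z=w'$. Apply \eqref{Eqn=CS} and \eqref{Eqn=Rules}.

\noindent (2) Write $X_i=\sum_aX_{i,a}\ot e_a$ and define $R_i:\cH_i\ot\cK_i\to\cH_i$ by $R_i(\xi\ot e_a)=X_{i,a}\xi$. Then $R_iR_i^*=\rho_i$ and $\Vert R_i\Vert_2\le1$. Let $y=P^{1/2}$ and let $z$ be the map $\xi\mapsto P^{1/2}\xi\ot w$. Then
\[
\Tr(y^*Rz)=\sum_aW_a\Tr\Big(P\bigotimes_iX_{i,a_i}\Big)=(T_P\ot W)(X_1,\dots,X_k).
\]
Since $zz^*=P\ot ww^*$, the claim follows from \eqref{Eqn=CS} and \eqref{Eqn=Rules}.
\end{proof}

\subsection{Entropy}
We write $H$ for the von Neumann entropy, $H(A|B)=H(AB)-H(B)$ for conditional entropy, $I(A:B|C)=H(A|C)-H(A|BC)$ for conditional mutual information and $D(\rho\Vert\sigma)$ for relative entropy. We use the following standard facts, see \cite[Chapter 5]{Wat} and \cite{AF}.
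\begin{itemize}
\item Strong subadditivity: $H(A|BC)\le H(A|B)$. Relative entropy decreases under channels.
\item $I(A:B)\le2\log\dim A$, and $I(Y:B)\le\log\dim B$ if the system $Y$ is classical.
\item Pinsker's inequality: $\Vert\rho-\sigma\Vert_1^2\le2D(\rho\Vert\sigma)$.
\item The Alicki--Fannes inequality: $\rho_{AB}\mapsto H(A|B)$ is uniformly continuous in trace norm, with a modulus that depends only on $\dim A$.
\end{itemize}
The \emph{total correlation} of a state $\rho$ on systems $A_1,\dots,A_m$ with marginals $\rho_j$ is
\begin{equation}\label{Eqn=TC}
\mathrm{TC}(\rho)=D(\rho\Vert\rho_1\ot\dots\ot\rho_m)=\sum_{j=1}^m\big(H(A_j)-H(A_j|A_1\dots A_{j-1})\big).
\end{equation}

\begin{dfn}
A \emph{complete measurement} on $\cK$ is a finite family $(u_a)_{a\in\cA}$ in $\cK$ such that $\sum_au_au_a^*=1$ and the operators $u_au_a^*$ span $\cB(\cK)$.
\end{dfn}

\noindent To get one, choose vectors $v_a$ such that the $v_av_a^*$ span $\cB(\cK)$ and put $u_a=(\sum_bv_bv_b^*)^{-1/2}v_a$. A tensor product of complete measurements is complete. Measuring a system $A$ replaces it by a classical system $Y$, through the channel $\rho\mapsto(\langle\rho u_a,u_a\rangle)_a$.

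\section{Multiplicativity of positive tensors}\label{Sect=Mult}

\subsection{Decoupling a small set of sites}
Fix a complete measurement $(u_a)_{a\in\cA}$ on a space $\cK$ of dimension $d$.

\begin{lem}\label{Lem=Measure}
For every $\eta>0$ there is $C>0$ such that $I(A:B)\le\eta+C\,I(Y:B)$ for every system $B$ and every state on $AB$. Here $A$ has Hilbert space $\cK$ and $Y$ is the result of measuring $A$.
\end{lem}

\begin{proof}
By completeness there are $f_a\in\cB(\cK)$ with $x=\sum_a\langle xu_a,u_a\rangle f_a$ for all $x\in\cB(\cK)$. Put $Z=\rho_{AB}-\rho_A\ot\rho_B$ and $Z_a=(u_a^*\ot1)Z(u_a\ot1)$. Then $Z=\sum_af_a\ot Z_a$, and $\sum_a\Vert Z_a\Vert_1=\Vert\rho_{YB}-\rho_Y\ot\rho_B\Vert_1$. By Pinsker's inequality,
\[
\Vert Z\Vert_1\le\max_a\Vert f_a\Vert_1\,\sqrt{2I(Y:B)} .
\]
The quantity $I(A:B)$ is the difference of the values of $H(A|B)$ at $\rho_A\ot\rho_B$ and at $\rho_{AB}$. So by the Alicki--Fannes inequality there is $\theta>0$, independent of $B$, such that $I(Y:B)\le\theta$ implies $I(A:B)\le\eta$. Take $C=1+2\theta^{-1}\log d$.
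\end{proof}

\noindent Let $\rho$ be a state on $\cK^{\ot n}$ and let $M,S\subseteq\{1,\dots,n\}$ be disjoint. Measure each site in $M$. For $a\in\cA^M$ we write $p_a$ for the probability of the outcome $a$, and $\rho_{S|a}$ for the state of the sites in $S$ given this outcome. Outcomes of probability zero are ignored.

\begin{prop}\label{Prop=Decouple}
For every $\eta>0$ there are $c>0$ and $n_0$ with the following property. For every $n\ge n_0$ and every state $\rho$ on $\cK^{\ot n}$ there are disjoint sets $M,S$ such that
\[
|S|\ge cn,\qquad|M|\le\eta|S|,\qquad\sum_{a\in\cA^M}p_a\,\mathrm{TC}(\rho_{S|a})\le\eta|S| .
\]
\end{prop}

\begin{proof}
It suffices to obtain the last inequality with $3\eta$ in place of $\eta$. Write $A_j$ for the site $j$ and $Y_j$ for the result of measuring it. For $l+m<n$ define
\[
g(l,m)=\mathbb E\,H(A_j|Y_MA_S),\qquad\iota(l,m)=\mathbb E\,I(Y_j:A_S|Y_M),
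\]
where $\mathbb E$ is the average over all disjoint $\{j\},M,S$ with $|M|=l$ and $|S|=m$. By strong subadditivity $g$ is nonincreasing in both variables, and $0\le g(l,0)\le\log d$. Applying Lemma \ref{Lem=Measure} to each outcome of $Y_M$ gives
\begin{equation}\label{Eqn=gi}
g(l,0)-g(l,m)\le\eta+C\,\iota(l,m).
\end{equation}
If $K+m\le n$, the chain rule gives
\begin{equation}\label{Eqn=Chain}
\sum_{l=0}^{K-1}\iota(l,m)=\mathbb E_{|M|=K,\,|S|=m}\,I(Y_M:A_S)\le m\log d .
\end{equation}

\noindent Choose integers $N\ge\max(2,\eta^{-1})$ and $J\ge\max(1,\eta^{-1}\log d)$ with $CN\log d\le\eta(N^2-1)$. Put $n_0=2N^{2J}$ and $c=1/(2n_0)$. For $n\ge n_0$ let $b=\lfloor n/n_0\rfloor\ge cn$. The numbers $g(bN^{2j},0)$, $0\le j\le J$, are nonincreasing and lie in $[0,\log d]$. So there is $j<J$ such that
\[
l=bN^{2j},\qquad m=Nl,\qquad K=N^2l
\]
satisfy $g(K,0)\ge g(l,0)-\eta$. Note that $m\le K\le n/2$. By \eqref{Eqn=Chain} there is $l'$ with $l\le l'<K$ and
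\[
C\,\iota(l',m)\le\frac{Cm\log d}{K-l}\le\eta .
\]
Using monotonicity and \eqref{Eqn=gi} we find
\[
g(l,m)\ge g(l',m)\ge g(l',0)-2\eta\ge g(K,0)-2\eta\ge g(l,0)-3\eta .
\]
By \eqref{Eqn=TC}, the average of $\sum_ap_a\mathrm{TC}(\rho_{S|a})$ over disjoint $M,S$ with $|M|=l$ and $|S|=m$ is
\[
\sum_{s=0}^{m-1}\big(g(l,0)-g(l,s)\big)\le3\eta m .
\]
Some pair $(M,S)$ is at most the average. Finally $m\ge b\ge cn$ and $l=m/N\le\eta m$.
\end{proof}

\subsection{From relative entropy to domination}
The next lemma is a form of the substate theorem \cite{JRS}. We include a proof, using the construction of Datta and Renner \cite{DR}.

\begin{lem}\label{Lem=Smooth}
Let $\xi\in\cH\ot\cK$ be a unit vector with marginal $\rho$ on $\cH$, let $\sigma$ be a state on $\cH$ and let $s>0$. There is a contraction $G\in\cB(\cH)$ with
\[
G\rho G^*\le e^s\sigma,\qquad\Vert(G\ot1)\xi-\xi\Vert^2\le\frac{2(D(\rho\Vert\sigma)+1)}{s}.
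\]
\end{lem}

\begin{proof}
Put $\alpha=e^s\sigma$ and $\Delta=(\rho-\alpha)_+$, so that $\rho\le\alpha+\Delta$. Let $E$ be the support projection of $\Delta$ and let $p=\Tr(\rho E)$. Then $\Tr\Delta\le p$ and $\Tr(\sigma E)\le e^{-s}p$. Measuring $\{E,1-E\}$ gives
\[
D(\rho\Vert\sigma)\ge ps+(1-p)\log(1-p)\ge ps-1 .
\]
Hence $\Tr\Delta\le(D(\rho\Vert\sigma)+1)/s$. Let $G=\alpha^{1/2}(\alpha+\Delta)^{-1/2}$, with the inverse taken on the support. Then $G^*G\le1$ and $G\rho G^*\le\alpha$. Since $1-\operatorname{Re}G\ge0$ and $(\alpha+\Delta)^{1/2}\ge\alpha^{1/2}$,
\[
\begin{split}
\tfrac12\Vert(G\ot1)\xi-\xi\Vert^2&\le\Tr\big(\rho(1-\operatorname{Re}G)\big)\le\Tr\big((\alpha+\Delta)(1-\operatorname{Re}G)\big)\\
&=\Tr(\alpha+\Delta)-\Tr\big(\alpha^{1/2}(\alpha+\Delta)^{1/2}\big)\le\Tr\Delta .\qedhere
\end{split}
\]
\end{proof}

\subsection{Tensor powers}

\begin{prop}\label{Prop=Powers}
For every positive operator $P$ on $\bigotimes_{i=1}^k\cH_i$ and every $n$ we have $Q(P^{\ot n})=Q(P)^n$.
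\end{prop}

\begin{proof}
We may assume $P\neq0$. Write $T=T_P$, $Q=Q(P)>0$ and $\lambda_n=\Vert T^{\ot n}\Vert\le\Vert P\Vert_2^n$. By \eqref{Eqn=Super} and Fekete's lemma the limit $\Lambda=\lim_n\lambda_n^{1/n}$ exists, and
\begin{equation}\label{Eqn=Fekete}
Q^n\le\lambda_n\le\Lambda^n,\qquad\log(\Lambda^n/\lambda_n)=o(n).
\end{equation}
We must show that $\Lambda\le Q$. Fix a complete measurement $(u_a)_{a\in\cA_i}$ on each $\cK_i=S_2(\cH_i)$, and put $L=\prod_i|\cA_i|$. Fix $\eta>0$, and let $c,n_0$ be given by Proposition \ref{Prop=Decouple} for the product measurement on $\cK=\bigotimes_i\cK_i$. For $n\ge n_0$ choose unit vectors $X_i\in\cK_i^{\ot n}$ with $|T^{\ot n}(X_1,\dots,X_k)|=\lambda_n$.

\vspace{0.2cm}

\noindent\textbf{Step 1: conditioning.} Apply Proposition \ref{Prop=Decouple} to the pure state on $\cK^{\ot n}$ given by $X_1\ot\dots\ot X_k$. We obtain sets $M,S$. Let $R$ be the set of remaining sites, and let $l,m,r$ be the sizes of $M,S,R$. Thus $l+m+r=n$, $l\le\eta m$ and $m\ge cn$. For $a\in\cA_i^M$ put
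\[
u_a=\bigotimes_{j\in M}u_{a_j},\qquad X_{i,a}=(u_a^*\ot1)X_i\in S_2(\cH_i^{\ot S})\ot\cK_i^{\ot R},\qquad p_{i,a}=\Vert X_{i,a}\Vert^2 .
\]
Then $\Vert u_a\Vert\le1$, $\sum_ap_{i,a}=1$ and $X_i=\sum_au_a\ot X_{i,a}$. Let $\rho_{i,a}$ be the left marginal on $\cH_i^{\ot S}$ of the unit vector $p_{i,a}^{-1/2}X_{i,a}$. Let $\sigma_{i,a}=\bigotimes_{j\in S}\sigma_{i,a,j}$ be the product of the one-site marginals of $\rho_{i,a}$.

The state and the measurement are both products over $i$. So the outcomes for different $i$ are independent, and the conditional states are products over $i$. Total correlation does not increase when each site $\cK$ is traced down to $\cH_i$. Therefore, for each $i$,
\begin{equation}\label{Eqn=SmallD}
\sum_ap_{i,a}\,D(\rho_{i,a}\Vert\sigma_{i,a})\le\eta m .
\end{equation}

\noindent\textbf{Step 2: truncation.} Put $s=8k^2(\eta m+1)$. Apply Lemma \ref{Lem=Smooth} to the vector $p_{i,a}^{-1/2}X_{i,a}$ and the state $\sigma_{i,a}$ to get a contraction $G_{i,a}$ on $\cH_i^{\ot S}$. Put
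\[
X'_{i,a}=(G_{i,a}\ot1)X_{i,a},\qquad X_i'=\sum_au_a\ot X'_{i,a}.
\]
Then $\Vert X'_{i,a}\Vert\le1$, and the left marginal $\rho'_{i,a}$ of $X'_{i,a}$ satisfies $\rho'_{i,a}\le e^s\sigma_{i,a}$. The map $(Z_a)_a\mapsto\sum_au_a\ot Z_a$ is the adjoint of an isometry. Hence $\Vert X_i'\Vert\le1$ and, by \eqref{Eqn=SmallD},
\[
\Vert X_i-X_i'\Vert^2\le\sum_a\Vert X_{i,a}-X'_{i,a}\Vert^2\le\frac{2(\eta m+1)}{s}=\frac1{4k^2}.
\]
Replacing the $X_i$ by the $X_i'$ one at a time changes the value of $T^{\ot n}$ by at most $\lambda_n/(2k)$ each time. So
\begin{equation}\label{Eqn=Half}
|T^{\ot n}(X_1',\dots,X_k')|\ge\lambda_n/2 .
\end{equation}

\noindent\textbf{Step 3: splitting off $S$.} Fix $a_i\in\cA_i^M$ for $1\le i\le k$. The square root is operator monotone and $P^{\ot m}\ge0$. Since $\Vert\sigma_{i,a,j}^{1/2}\Vert_2=1$, we get
\[
T^{\ot m}\big((\rho'_{1,a_1})^{1/2},\dots,(\rho'_{k,a_k})^{1/2}\big)\le e^{ks/2}\prod_{j\in S}T\big(\sigma_{1,a_1,j}^{1/2},\dots,\sigma_{k,a_k,j}^{1/2}\big)\le e^{ks/2}Q^m .
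\]
Apply Lemma \ref{Lem=CS} (2) to $P^{\ot m}$ and $W=T^{\ot r}$. By \eqref{Eqn=Rules} we have $T^{\ot m}\ot W\ot\ov W\simeq T^{\ot(m+2r)}$, which has norm at most $\Lambda^{m+2r}$. Hence
\begin{equation}\label{Eqn=Term}
|T^{\ot(m+r)}(X'_{1,a_1},\dots,X'_{k,a_k})|\le e^{ks/4}Q^{m/2}\Lambda^{m/2+r}.
\end{equation}

\noindent\textbf{Step 4: conclusion.} By multilinearity,
\[
T^{\ot n}(X_1',\dots,X_k')=\sum_{a_1,\dots,a_k}T^{\ot l}(u_{a_1},\dots,u_{a_k})\;T^{\ot(m+r)}(X'_{1,a_1},\dots,X'_{k,a_k}).
\]
There are at most $L^l$ terms, and the first factor of each has modulus at most $\Lambda^l$. So \eqref{Eqn=Half} and \eqref{Eqn=Term} give
\[
\lambda_n\le2L^le^{ks/4}\Lambda^n(Q/\Lambda)^{m/2}.
\]
Take logarithms, divide by $m$, and use $l\le\eta m$ and $m\ge cn$. We obtain
\[
\frac12\log\frac\Lambda Q\le\eta(\log L+2k^3)+\frac{2k^3+\log2+\log(\Lambda^n/\lambda_n)}{cn}.
\]
By \eqref{Eqn=Fekete} the last term tends to $0$ as $n\to\infty$. Since $L$ does not depend on $\eta$, letting $\eta\to0$ gives $\Lambda\le Q$.
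\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Main}]
(1) By Lemma \ref{Lem=CS} (1), \eqref{Eqn=Rules} and Proposition \ref{Prop=Powers},
\[
Q(P\ot P')^2\le Q(P\ot P)\,Q(P'\ot P')=Q(P)^2Q(P')^2 .
\]
The reverse inequality is \eqref{Eqn=Super}.

\noindent (2) The inequality is \eqref{Eqn=Super} for $\bigotimes_jW_j$ and its conjugate. The equality follows from (1), since each $W_j\ot\ov W_j$ is positive by \eqref{Eqn=Rules}. If $W=\ov W$, it gives $\Vert W^{\ot2n}\Vert=\Vert W\ot W\Vert^n$, and the limit exists by Fekete's lemma.
\end{proof}

\subsection{A multilinear Cauchy--Schwarz inequality}
For $k=2$ and $W_{ab}=\delta_{ab}$ the following is Haagerup's inequality, which underlies the operator Hilbert space $OH$ \cite{Pis}. In general it computes the jointly completely bounded norm of a multilinear form on $OH$.

\begin{cor}\label{Cor=OH}
For every $k$-tensor $W$ and all matrices $x_{i,a}\in M_{N_i}(\mathbb C)$,
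\[
\Big\Vert\sum_{a_1,\dots,a_k}W_{a_1\dots a_k}\,x_{1,a_1}\ot\dots\ot x_{k,a_k}\Big\Vert\le\Vert W\ot\ov W\Vert^{1/2}\prod_{i=1}^k\Big\Vert\sum_ax_{i,a}\ot\ov x_{i,a}\Big\Vert^{1/2}.
\]
The constant is optimal for every $W$.
\end{cor}

\begin{proof}
Let $Z$ be the matrix on the left and put $E_i=\sum_ax_{i,a}\ot\ov x_{i,a}$. Let $X_i$ be the vector with coordinates $\Tr(x_{i,a^1}x_{i,b^1}^*\cdots x_{i,a^n}x_{i,b^n}^*)$, indexed by $(a^1,b^1,\dots,a^n,b^n)$. Then
\[
\Tr((ZZ^*)^n)=(W\ot\ov W)^{\ot n}(X_1,\dots,X_k),\qquad\Vert X_i\Vert^2=\Tr((E_iE_i^*)^n)\le N_i^2\Vert E_i\Vert^{2n}.
\]
By Theorem \ref{Thm=Main}, $\Vert Z\Vert^{2n}\le\Vert W\ot\ov W\Vert^n\prod_iN_i\Vert E_i\Vert^n$. Take $2n$-th roots and let $n\to\infty$.

By the first inequality in \eqref{Eqn=CS}, $Q(ww^*)$ is attained at positive $Y_i$ with $\Vert Y_i\Vert_2=1$. Let $x_{i,a}$ be the $a$-th column of $Y_i^{1/2}$, padded with zeros to a square matrix. Then $\Vert E_i\Vert=\Vert Y_i\Vert_2=1$ and $\Vert Z\Vert^2=\Vert(\bigotimes_iY_i^{1/2})w\Vert^2=Q(ww^*)=\Vert W\ot\ov W\Vert$.
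\end{proof}

\section{Weak multiplicativity}\label{Sect=Weak}

\noindent A quantum channel is a completely positive trace preserving map $\Phi$ between matrix algebras. Its conjugate is $\ov\Phi(x)=\ov{\Phi(\ov x)}$. For $d\ge2$ let $\Pi_d$ be the projection onto the antisymmetric subspace of $\mathbb C^d\ot\mathbb C^d$. The following computation is well known, see \cite{WH, VW}.

\begin{lem}\label{Lem=Anti}
We have $\hs(\Pi_d)=\frac12$ and $\hs(\Pi_d\ot\Pi_d)=\frac{d-1}{2d}$.
\end{lem}

\begin{proof}
For unit vectors $\xi,\zeta\in\mathbb C^d$ we have $\Vert\Pi_d(\xi\ot\zeta)\Vert^2=\frac12(1-|\langle\xi,\zeta\rangle|^2)$. For two copies, view the unit vectors of the two parties as $d\times d$ matrices $x,y$, and put $f=|\Tr(x^*y)|^2\le1$. Writing $\Pi_d$ in terms of the flip, the value to be maximized is
\[
\tfrac14\big(1-\Vert x^*y\Vert_2^2-\Vert yx^*\Vert_2^2+f\big)\le\tfrac14\big(1+(1-\tfrac2d)f\big)\le\tfrac{d-1}{2d}.
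\]
Equality holds for $x=y=d^{-1/2}1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Weak}]
(1) For $M\ge0$ define a $2k$-tensor by
\[
W_M(\xi_1,\zeta_1,\dots,\xi_k,\zeta_k)=\langle M(\xi_1\ot\dots\ot\xi_k),\ov\zeta_1\ot\dots\ot\ov\zeta_k\rangle .
\]
By the Cauchy--Schwarz inequality $\Vert W_M\Vert=\hs(M)$. Also $W_{M\ot M'}=W_M\ot W_{M'}$ and $\ov{W_M}=W_{\ov M}$. So the first inequality follows from Theorem \ref{Thm=Main} (2). If $M\le1$, then $M\ot\ov M\le M\ot1$. A marginal of a product state is a convex combination of pure product states, so $\hs(M\ot1)=\hs(M)$. This gives the second inequality. By Lemma \ref{Lem=Anti}, any admissible exponent satisfies $\frac{d-1}{2d}\le2^{-2\alpha}$ for all $d$, so $\alpha\le\frac12$.

\vspace{0.2cm}

\noindent (2) Let $p\ge2$ be an integer and define a $2p$-tensor by
\[
W_\Phi(\xi_1,\zeta_1,\dots,\xi_p,\zeta_p)=\Tr\big(\Phi(\xi_1\zeta_1^{t})\cdots\Phi(\xi_p\zeta_p^{t})\big).
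\]
By complete positivity, $\Phi(\xi\zeta^*)=\Phi(\xi\xi^*)^{1/2}V\Phi(\zeta\zeta^*)^{1/2}$ for a contraction $V$. So H\"older's inequality gives $\Vert\Phi(\xi\zeta^*)\Vert_p\le\nu_p(\Phi)$ for unit vectors, and then $\Vert W_\Phi\Vert\le\nu_p(\Phi)^p$. Equality holds because $\nu_p(\Phi)$ is attained at a pure state. Also $W_{\Phi\ot\Psi}=W_\Phi\ot W_\Psi$ and $\ov{W_\Phi}=W_{\ov\Phi}$. Theorem \ref{Thm=Main} (2) now gives all but the last inequality. That inequality holds because $\id\ot\ov\Phi$ maps states to states and $\nu_p(\Phi\ot\id)=\nu_p(\Phi)$ \cite{AHW}. The case $p=\infty$ follows by letting $p\to\infty$.
\end{proof}

\noindent For a bipartite state $\rho$ let $E_R(\rho)$ be the minimum of $D(\rho\Vert\sigma)$ over separable states $\sigma$, and let $E_R^\infty(\rho)=\lim_nE_R(\rho^{\ot n})/n$. For the antisymmetric state $\alpha_d=\Pi_d/\Tr\Pi_d$, the upper bound below is due to Vollbrecht and Werner \cite{VW}. The lower bound $\frac12\log\frac43$ was proved in \cite{CSW}.

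\begin{cor}\label{Cor=Anti}
For every $d\ge2$ we have $E_R^\infty(\alpha_d)=\frac12\log\frac{2d}{d-1}$.
\end{cor}

\begin{proof}
Let $\sigma$ be a separable state on $n$ copies. Measuring the projection $\Pi_d^{\ot n}$ and using Theorem \ref{Thm=Weak} (1) and Lemma \ref{Lem=Anti}, we get
\[
D(\alpha_d^{\ot n}\Vert\sigma)\ge-\log\Tr(\sigma\Pi_d^{\ot n})\ge-\log\hs(\Pi_d^{\ot n})\ge\tfrac n2\log\tfrac{2d}{d-1}.
\]
Conversely, average the optimal product state of Lemma \ref{Lem=Anti} over the unitaries $U\ot U$ on the first copy and, independently, $V\ot V$ on the second. The result $\sigma$ is separable. It is the sum of $\frac{d-1}{2d}\,\alpha_d\ot\alpha_d$ and a positive operator with orthogonal support. So $D(\alpha_d^{\ot2n}\Vert\sigma^{\ot n})=n\log\frac{2d}{d-1}$.
\end{proof}

\section{Rapid Decay}\label{Sect=RD}

\subsection{Definition of Rapid Decay}
Let $\bG$ be a compact quantum group with Haar state $h$. For $\alpha\in\Irr(\bG)$ choose a unitary representative $u^\alpha\in\cB(\cH_\alpha)\ot\Pol(\bG)$, and put $n_\alpha=\dim\cH_\alpha$. For $F\subseteq\Irr(\bG)$ let $\Pol_F$ be the span of the coefficients of the $u^\alpha$ with $\alpha\in F$. Put
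\[
c_\bG(F)=\sup\{\Vert x\Vert\;:\;x\in\Pol_F,\ \Vert x\Vert_h\le1\},
\]
where $\Vert x\Vert$ is the norm of the reduced C$^*$-algebra and $\Vert x\Vert_h=h(x^*x)^{1/2}$.

\begin{dfn}
A (central) \emph{length} is a function $\ell:\Irr(\bG)\to[0,\infty)$ with $\ell(1)=0$, $\ell(\ov\alpha)=\ell(\alpha)$ and $\ell(\gamma)\le\ell(\alpha)+\ell(\beta)$ whenever $\gamma\subseteq\alpha\ot\beta$. The dual $\widehat\bG$ has (RD) if there are a length $\ell$ and a polynomial $q$ such that $c_\bG(\{\ell\le r\})\le q(r)$ for all $r\in\mathbb N$.
\end{dfn}

\noindent This is equivalent to the definition used in \cite{CF}, by \cite[Proposition and Definition 3.5]{Ver}. If $\widehat\bG$ has (RD), then $\bG$ is of Kac type, that is, $h$ is a trace \cite[Proposition 4.7]{Ver}.

\subsection{Direct products}
The reduced C$^*$-algebra of $\bG\times\bG'$ is the minimal tensor product of those of $\bG$ and $\bG'$. Its Haar state is $h\ot h'$, and $\Irr(\bG\times\bG')=\Irr(\bG)\times\Irr(\bG')$. The optimal constants in Haagerup inequalities turn out to be exactly multiplicative.

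\begin{thm}\label{Thm=Direct}
Let $\bG,\bG'$ be compact quantum groups of Kac type. For all finite nonempty $F\subseteq\Irr(\bG)$ and $F'\subseteq\Irr(\bG')$,
\[
c_{\bG\times\bG'}(F\times F')=c_\bG(F)\,c_{\bG'}(F').
\]
\end{thm}

\begin{proof}
Put $\cH_F=\bigoplus_{\alpha\in F}\cH_\alpha$. For $X\in S_2(\cH_F)$ with diagonal blocks $X_\alpha$ define
\[
\mathcal F(X)=\sum_{\alpha\in F}n_\alpha^{1/2}\,(\Tr\ot\id)\big((X_\alpha\ot1)u^\alpha\big).
\]
The orthogonality relations in the Kac case give $\Vert\mathcal F(X)\Vert_h^2=\sum_\alpha\Vert X_\alpha\Vert_2^2$. So $\mathcal F$ maps the unit ball of $S_2(\cH_F)$ onto the $\Vert\cdot\Vert_h$-unit ball of $\Pol_F$.

For a unitary representation $u$, the operator $(\id\ot h)(u)$ is the orthogonal projection onto the invariant vectors. Let $p_{\alpha\beta\gamma}$ be this projection for $u=u^\alpha_{14}u^\beta_{24}u^\gamma_{34}$. For finite $E\subseteq\Irr(\bG)$ define a positive operator on $\cH_F\ot\cH_E\ot\cH_E$ by
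\[
P_{F,E}=\bigoplus_{\alpha\in F,\ \beta,\gamma\in E}(n_\alpha n_\beta n_\gamma)^{1/2}\,p_{\alpha\beta\gamma}.
\]
For $X\in S_2(\cH_F)$ and $Y,Z\in S_2(\cH_E)$ we then have
\[
h\big(\mathcal F(X)\mathcal F(Y)\mathcal F(Z)\big)=\Tr\big(P_{F,E}(X\ot Y\ot Z)\big).
\]
Since $h$ is a trace, $\Vert x\Vert$ is the supremum of $|h(xyz)|$ over $y,z\in\Pol(\bG)$ with $\Vert y\Vert_h,\Vert z\Vert_h\le1$. Hence $c_\bG(F)=\sup_EQ(P_{F,E})$, and $Q(P_{F,E})$ is nondecreasing in $E$.

For the direct product, $P_{F\times F',E\times E'}=P_{F,E}\ot P_{F',E'}$. Every finite subset of $\Irr(\bG\times\bG')$ lies in some $E\times E'$. So the result follows from Theorem \ref{Thm=Main} (1) with $k=3$.
\end{proof}

\subsection{Graph products}
Theorem \ref{Thm=Direct} verifies the hypothesis on cliques in \cite[Theorem 4.9]{CF}. We give a direct proof of the reduction to cliques, which also yields an explicit polynomial. It uses the splitting into creation, diagonal and annihilation parts from \cite[Section 4]{CF} and \cite{CKL}.

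\vspace{0.2cm}

\noindent We recall the setting of \cite[Section 2]{CF}. Let $\Gamma$ be a finite simplicial graph with $N$ vertices. For $v\in V\Gamma$ let $\bA_v$ be a unital C$^*$-algebra with a faithful tracial state $\tau_v$. Let $(\cH_v,\xi_v)$ be its GNS-space and put $\cH_v^\circ=\xi_v^\perp$. A \emph{shuffle} of a word in $V\Gamma$ is a sequence of interchanges of consecutive letters that are adjacent in $\Gamma$. A word is \emph{reduced} if no shuffle makes two equal letters consecutive.

Fix orthonormal bases $\cE_v$ of the spaces $\cH_v^\circ$. A \emph{monomial} is a finite sequence in $\bigsqcup_v\cE_v$ whose underlying word is reduced, taken up to shuffles. The monomials form an orthonormal basis of the graph product Hilbert space $\cH$, and the empty monomial is the vacuum $\Omega$. The representations $\lambda_v:\cB(\cH_v)\to\cB(\cH)$ have commuting ranges for adjacent vertices. The reduced graph product $\bA_\Gamma$ is generated by the $\lambda_v(\bA_v)$, which we identify with $\bA_v$. The algebras of a clique generate their minimal tensor product. We write $\Vert x\Vert_\tau=\Vert x\Omega\Vert$.

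\begin{prop}\label{Prop=Cliques}
Let $V_v\subseteq\ker\tau_v$ be finite dimensional self-adjoint subspaces. Let $c\ge1$ be such that $\Vert y\Vert\le c\Vert y\Vert_\tau$ for every clique $K$ and every $y\in\bigotimes_{v\in K}V_v$. Let $x$ be a linear combination of products $a_1\cdots a_s$ with $0\le s\le r$, $a_j\in V_{v_j}$ and $(v_1,\dots,v_s)$ reduced. Then
\[
\Vert x\Vert\le2^N(r+1)^{2N}c\,\Vert x\Vert_\tau .
\]
\end{prop}

\begin{proof}
Choose an orthonormal basis of $V_v$ consisting of self-adjoint elements, and choose $\cE_v$ to contain its image under $a\mapsto a\xi_v$. Then $x=\sum_\gamma x_\gamma a_\gamma$, where $\gamma$ runs over monomials of length at most $r$ in these basis elements and $a_\gamma$ is the corresponding product. Since $a_\gamma\Omega=\gamma$, we have $\Vert x\Vert_\tau^2=\sum_\gamma|x_\gamma|^2$.

Let $p_v$ be the image under $\lambda_v$ of the projection onto $\cH_v^\circ$. It projects onto the monomials that can be shuffled to start at $v$. So $p_vp_w=0$ if $v$ and $w$ are distinct and not adjacent. For $e\in\cE_v$ let $L(e)=\lambda_v(e\xi_v^*)$. A basis element $a\in V_v$ with $a\xi_v=e$ splits as
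\[
a=a^++a^0+a^-,\qquad a^+=L(e),\quad a^0=p_vap_v,\quad a^-=L(e)^* .
\]

\noindent\textbf{The nonzero terms.} Expand $a_\gamma=a_1\cdots a_s$ into terms $a_1^{\epsilon_1}\cdots a_s^{\epsilon_s}$. Call a pair $i<j$ \emph{bad} if $\epsilon_i\in\{0,-\}$, $\epsilon_j\in\{+,0\}$, and $v_i,v_j$ are equal or not adjacent. We claim that a term with a bad pair vanishes. Take such a pair with $j-i$ minimal. By minimality, each factor of type $+$ or $0$ between positions $i$ and $j$ can be shuffled to the left past the intermediate factors of type $-$ and past the factor $i$. The factor $j$ can then be shuffled past the remaining ones, so that it directly follows the factor $i$. The word is reduced, so $v_i\ne v_j$. Then $a_i^{\epsilon_i}a_j^{\epsilon_j}=a_i^{\epsilon_i}p_{v_i}p_{v_j}a_j^{\epsilon_j}=0$, which proves the claim.

In a term without bad pairs the factors can be shuffled into the order $+,0,-$, and those of type $0$ lie on a clique $K$. Such terms therefore correspond to factorizations $\gamma=\alpha\kappa\widetilde\beta$, where $\kappa$ has one letter at each vertex of a clique $K$ and $\widetilde\beta$ is the reverse of a monomial $\beta$. The term equals
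\[
L(\alpha)\,p_Ka_\kappa p_K\,L(\beta)^*,\qquad p_K=\prod_{v\in K}p_v,\quad L(e_1\dots e_t)=L(e_1)\cdots L(e_t).
\]

\noindent\textbf{The estimate.} The \emph{content} of a monomial is the function that counts its letters at each vertex. Shuffles preserve the order of the letters at any one vertex. So a factorization of a monomial is determined by the contents of the factors. The operator $L(\alpha)$ sends a monomial $\delta$ to $\alpha\delta$ if this is reduced, and to $0$ otherwise. Hence the $L(\alpha)$ with $\alpha$ of a fixed content are partial isometries with mutually orthogonal ranges.

Fix $K$ and the contents of $\alpha$ and $\beta$. The corresponding part of $x$ is
\[
\sum_{\alpha,\beta}L(\alpha)\,p_K\,y_{\alpha\beta}\,p_K\,L(\beta)^*,\qquad y_{\alpha\beta}=\sum_\kappa x_{\alpha\kappa\widetilde\beta}\,a_\kappa\in\bigotimes_{v\in K}V_v,
\]
where coefficients that are not defined are read as $0$. Each $\gamma$ occurs at most once, so $\sum_{\alpha,\beta}\Vert y_{\alpha\beta}\Vert_\tau^2\le\Vert x\Vert_\tau^2$. The rows $(L(\alpha))_\alpha$ and $(L(\beta))_\beta$ are contractions. So this part has norm at most
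\[
\Big(\sum_{\alpha,\beta}\Vert y_{\alpha\beta}\Vert^2\Big)^{1/2}\le c\Vert x\Vert_\tau .
\]
There are at most $2^N(r+1)^{2N}$ choices of $K$ and of the two contents.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=RD}]
By \cite[Theorem 3.4]{CF}, the reduced C$^*$-algebra of $\bG$ with its Haar state is the reduced graph product of those of the $\bG_v$. Moreover, the nontrivial irreducible representations of $\bG$ are the products $\alpha_1\ot\dots\ot\alpha_s$ with $(v_1,\dots,v_s)$ reduced and $\alpha_j\in\Irr(\bG_{v_j})$ nontrivial. If $\widehat\bG$ has (RD), restricting the length shows that each $\widehat\bG_v$ has (RD).

Conversely, suppose that $\widehat\bG_v$ has (RD) with length $\ell_v$ and polynomial $q_v$. Then $\bG_v$ is of Kac type, and $q_v(r)\ge1$ for $r\in\mathbb N$. Adding $1$ to $\ell_v$ on the nontrivial representations, we may assume that $\ell_v\ge1$ there. The formula
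\[
\ell(\alpha_1\ot\dots\ot\alpha_s)=\sum_j\ell_{v_j}(\alpha_j)
\]
defines a length on $\Irr(\bG)$ \cite[Lemma 4.4]{CF}.

Let $x\in\Pol_{\{\ell\le r\}}$. Then $x$ is as in Proposition \ref{Prop=Cliques} with $V_v=\Pol_{F_v}$, for finite sets $F_v\subseteq\{0<\ell_v\le r\}$ that are closed under conjugation. By Theorem \ref{Thm=Direct}, applied repeatedly on each clique, we may take $c=\prod_vq_v(r)$. Therefore
\[
c_\bG(\{\ell\le r\})\le2^N(r+1)^{2N}\prod_{v\in V\Gamma}q_v(r),
\]
and $\widehat\bG$ has (RD).
\end{proof}

\begin{thebibliography}{AHW00}

\bibitem[AlFa04]{AF} R. Alicki, M. Fannes, \emph{Continuity of quantum conditional information}, J. Phys. A {\bf 37} (2004), L55--L57.

\bibitem[AHW00]{AHW} G. Amosov, A. Holevo, R. Werner, \emph{On some additivity problems in quantum information theory}, Probl. Inf. Transm. {\bf 36} (2000), 305--313.

\bibitem[BrHa17]{BH} F. Brand\~ao, A. Harrow, \emph{Quantum de Finetti theorems under local measurements with applications}, Comm. Math. Phys. {\bf 353} (2017), 469--506.

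\bibitem[CaFi17]{CF} M. Caspers, P. Fima, \emph{Graph products of operator algebras}, J. Noncommut. Geom. {\bf 11} (2017), 367--411, arXiv:1411.2799.

\bibitem[CKL21]{CKL} M. Caspers, M. Klisse, N. Larsen, \emph{Graph product Khintchine inequalities and Hecke C$^*$-algebras: Haagerup inequalities, (non)simplicity, nuclearity and exactness}, J. Funct. Anal. {\bf 280} (2021), 108795.

\bibitem[CSW12]{CSW} M. Christandl, N. Schuch, A. Winter, \emph{Entanglement of the antisymmetric state}, Comm. Math. Phys. {\bf 311} (2012), 397--422.

\bibitem[CHR13]{CHR} L. Ciobanu, D. Holt, S. Rees, \emph{Rapid decay is preserved by graph products}, J. Topol. Anal. {\bf 5} (2013), 225--237.

\bibitem[DaRe09]{DR} N. Datta, R. Renner, \emph{Smooth entropies and the quantum information spectrum}, IEEE Trans. Inform. Theory {\bf 55} (2009), 2807--2815.

\bibitem[HaMo13]{HM} A. Harrow, A. Montanaro, \emph{Testing product states, quantum Merlin-Arthur games and tensor optimization}, J. ACM {\bf 60} (2013), Art. 3.

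\bibitem[Ha09]{Has} M. Hastings, \emph{Superadditivity of communication capacity using entangled inputs}, Nature Physics {\bf 5} (2009), 255--257.

\bibitem[HaWi08]{HW} P. Hayden, A. Winter, \emph{Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$}, Comm. Math. Phys. {\bf 284} (2008), 263--280.

\bibitem[JRS09]{JRS} R. Jain, J. Radhakrishnan, P. Sen, \emph{A property of quantum relative entropy with an application to privacy in quantum communication}, J. ACM {\bf 56} (2009), Art. 33.

\bibitem[Jo90]{Jol} P. Jolissaint, \emph{Rapidly decreasing functions in reduced C$^*$-algebras of groups}, Trans. Amer. Math. Soc. {\bf 317} (1990), 167--196.

\bibitem[LaWi17]{LW} C. Lancien, A. Winter, \emph{Flexible constrained de Finetti reductions and applications}, J. Math. Phys. {\bf 58} (2017), 092203.

\bibitem[Mo13]{Mon} A. Montanaro, \emph{Weak multiplicativity for random quantum channels}, Comm. Math. Phys. {\bf 319} (2013), 535--555.

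\bibitem[Pi96]{Pis} G. Pisier, \emph{The operator Hilbert space $OH$, complex interpolation and tensor norms}, Mem. Amer. Math. Soc. {\bf 122} (1996), no. 585.

\bibitem[RaTa12]{RT} P. Raghavendra, N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proceedings of SODA 2012, 373--387.

\bibitem[Ve07]{Ver} R. Vergnioux, \emph{The property of rapid decay for discrete quantum groups}, J. Operator Theory {\bf 57} (2007), 303--324.

\bibitem[VoWe01]{VW} K. Vollbrecht, R. Werner, \emph{Entanglement measures under symmetry}, Phys. Rev. A {\bf 64} (2001), 062307.

\bibitem[Wa18]{Wat} J. Watrous, \emph{The theory of quantum information}, Cambridge University Press, 2018.

\bibitem[WeHo02]{WH} R. Werner, A. Holevo, \emph{Counterexample to an additivity conjecture for output purity of quantum channels}, J. Math. Phys. {\bf 43} (2002), 4353--4357.

\end{thebibliography}

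\end{document}
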